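\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\T}{\mathbb{S}^1}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Generic groups of diffeomorphisms]{Generic finitely generated groups of diffeomorphisms of the circle and the interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that ping-pong is the only generic obstruction to density on the circle. For every $n\geq2$ and $0\leq r\leq\infty$, a generic $n$-tuple in $\Diff_+^r(\T)$ either plays ping-pong, and so generates a discrete free group, or generates a dense subgroup. For $r\geq1$ the ping-pong is generically uniformly hyperbolic. It follows that structurally stable tuples play ping-pong, and that a generic tuple with derivatives between $1/(2n-1)$ and $2n-1$ generates a dense subgroup; this constant is sharp. On the interval there is no such obstruction. For $1\leq r\leq\infty$, a generic triple in $\Diff_+^r(I)$ generates a dense subgroup, and a generic pair generates a subgroup with cocompact closure.
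\end{abstract}

\maketitle

\section{Introduction}

For a Polish group $G$, let $\Omega_n\subseteq G^n$ be the set of $n$-tuples which generate a dense subgroup. If $\Omega_n$ is comeager, $G$ is called \textit{generically topologically $n$-generated}. Schreier and Ulam \cite{SU} proved that almost every pair in a compact connected metrizable group lies in $\Omega_2$. Kuranishi \cite{K} studied dense $2$-generated subgroups of semisimple Lie groups. Winkelmann \cite{W} determined, for connected Lie groups, when dense and discrete finitely generated subgroups occur with positive measure.

\medskip

Akhmedov and Cohen \cite{AC} took up these questions for groups of transformations of $I=[0,1]$ and of $\T=\R/\mathbb{Z}$, as part of a program to understand their discrete and dense subgroups (see \cite{A1}). They proved that $\Homeo_+(I)$ is generically topologically $2$-generated, and that $\Diff_+^1(I)$ has a dense subgroup with ten generators. They asked for the least number of topological generators of $\Diff^r_+(I)$, and remarked that such generating sets appear to be scarce. On the circle they found open sets of tuples which play ping-pong and therefore miss $\Omega_n$. For later constructions of topological generators see \cite{A2,JC}, and for absolutely continuous homeomorphisms see \cite{I}. In this paper we determine the generic behavior on both manifolds, in every class $C^r$ with $r\in\{0,1,2,\dots,\infty\}$. We write $\Diff^0$ for $\Homeo$.

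\begin{defn}\label{def:pp}
Let $n\geq2$, let $f=(f_1,\dots,f_n)$ be a tuple in $\Homeo_+(\T)$, and let $S$ be the set of the $2n$ letters $f_i^{\pm1}$. We say that $f$ \textit{plays ping-pong} if there are pairwise disjoint nonempty sets $X_s$, $s\in S$, each a finite union of closed arcs, such that
$$s(X_t)\subseteq\mathrm{int}\,X_s\quad\text{whenever }t\neq s^{-1}.$$
Words are always read in the order in which their letters are applied. A reduced word is \textit{admissible for $t$} if its first letter is not $t^{-1}$. A $C^1$ tuple is \textit{Schottky} if the $X_s$ can be chosen so that, in addition, for some $L$ and all $t\in S$, every word of length $L$ admissible for $t$ has derivative less than $1$ on $X_t$.
\end{defn}

Playing ping-pong is a $C^0$-open condition, and being Schottky is a $C^1$-open condition. A ping-pong tuple freely generates a $C^0$-discrete group whose action is not minimal (see Section \ref{sec:stable}). Our main result says that generically every other tuple is at the opposite extreme.

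\begin{thm}\label{thm:circle}
Let $n\geq2$ and $0\leq r\leq\infty$. For a comeager set of tuples $f\in(\Diff_+^r(\T))^n$, either $f$ plays ping-pong or $\langle f_1,\dots,f_n\rangle$ is dense in $\Diff_+^r(\T)$. If $r\geq1$, ``plays ping-pong'' may be replaced by ``is Schottky''.
\end{thm}

No closeness to the identity is assumed. The theorem is a form of density of hyperbolicity for groups: wherever Schottky tuples are absent, a generic group approximates every diffeomorphism of the circle. In particular it gives a large explicit region of dense groups.

\begin{cor}\label{cor:sharp}
Let $n\geq2$ and $1\leq r\leq\infty$. Among the tuples in $\Diff_+^r(\T)$ with
$$\frac1{2n-1}<f_i'<2n-1\qquad(1\leq i\leq n),$$
a comeager set generate a dense subgroup. This fails if $2n-1$ is replaced by any larger number.
\end{cor}

Sullivan \cite{S} proved that stability implies hyperbolicity for Kleinian groups. We obtain a counterpart for diffeomorphisms of the circle. A tuple is \textit{structurally stable} if all nearby tuples are topologically conjugate to it.

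\begin{cor}\label{cor:stable}
Let $n\geq2$ and $0\leq r\leq\infty$. Suppose that all tuples in an open subset of $(\Diff_+^r(\T))^n$ generate freely, or that all generate discrete groups, or that none acts minimally. Then smooth Schottky tuples are dense in this subset. Moreover, every structurally stable tuple plays ping-pong.
\end{cor}

\begin{cor}\label{cor:ergodic}
Let $n\geq2$ and $2\leq r\leq\infty$. There is an open dense set of tuples in $(\Diff_+^r(\T))^n$ each of which is either Schottky, or acts minimally and is ergodic for Lebesgue measure.
\end{cor}

Our second theorem concerns the interval. Let $\pi(g)=(\log g'(0),\log g'(1))$.

\begin{thm}\label{thm:interval}
Let $n\geq2$ and $1\leq r\leq\infty$. For a comeager set of $n$-tuples in $\Diff_+^r(I)$, the closure of the generated group contains $\ker\pi$. Consequently $\Diff_+^r(I)$ is generically topologically $3$-generated, and the group generated by a generic pair has closure $\pi^{-1}(L)$ for a lattice $L\subset\R^2$.
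\end{thm}

No pair generates a dense subgroup of $\R^2$. So the number asked for in \cite{AC} is three, and topological generating sets of this size are typical rather than scarce.

\medskip

The proofs pass through groups which are very far from generic. We first perturb the tuple so that one point is fixed by two independent words. Near such a point the group approximates arbitrary jets. A closing lemma then produces, after a second perturbation, a word which is the identity on an interval. Commutators with this word turn approximation on a small interval into approximation on the whole manifold. Since $\Omega_n$ is a $G_\delta$ set, a dense set of these special tuples is enough. On the interval the first step is free, because the endpoints are fixed. On the circle we show that it can be carried out unless the tuple is approximated by Schottky tuples.

\medskip

Several ingredients are due to others. The essential outside input is a theorem of Deroin, Kleptsyn and Navas \cite{DKN2} on free groups of analytic diffeomorphisms; that paper also constructs ping-pong partitions for such groups when they are locally discrete. Coding points by expanding words goes back to Sullivan \cite{S}, and Deroin \cite{D} showed that these codes are essentially unique for locally discrete expanding analytic groups. The production of local flows by rescaling at a hyperbolic fixed point is due to Shcherbakov and Nakai (see \cite{N,R}). It gives approximation on an interval only, and does not by itself determine the closure of the group. For semigroups, Kleptsyn, Kudryashov and Okunev \cite{KKO} proved that a generic action on the circle is minimal or has a strictly absorbing domain. The constant in Corollary \ref{cor:sharp} comes from a paradoxical decomposition, as in the $\log 3$ theorem of Culler and Shalen \cite{CS}.

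\medskip

Our argument on the circle uses the intermediate value theorem, and we do not know what replaces it in higher dimensions.

\begin{question}
Let $M$ be a closed manifold of dimension at least two. Is there a dynamical description of a dense subset of the interior of the set of tuples which generate discrete subgroups of $\Diff_0^\infty(M)$?
\end{question}

\section{Generic Subgroups of $\Diff_+(\T)$}\label{sec:circle}

We will deduce Theorem \ref{thm:circle} from the following statement about smooth maps.

\begin{thm}\label{thm:smooth}
Let $n\geq2$. Every nonempty open subset of $(\Diff_+^\infty(\T))^n$ contains either a Schottky tuple, or a tuple generating a dense subgroup of $\Diff_+^\infty(\T)$ which contains a copy of $\mathbb{Z}^2$.
\end{thm}

We first fix notation for both $M=\T$ and $M=I$. Let $f$ be a tuple in $\Diff_+^\infty(M)$ and let $\Gamma$ be the group it generates. The free group $F$ on the letters $f_1,\dots,f_n$ acts on $M$ through $\Gamma$.

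The \textit{graph of $f$} has vertex set $M$. For each $(x,i)\in M\times\{1,\dots,n\}$ it has an edge, denoted $(x,i)$, from $x$ to $f_i(x)$. A word and a starting point determine a path, which has no backtracking exactly when the word is reduced. The stabilizer of $x$ in $F$ is the fundamental group of the component of $x$. A \textit{cycle} is an embedded closed path. Its \textit{multiplier} is the derivative of the corresponding word at the starting point. We write $\chi$ for the Euler characteristic of a finite graph.

\begin{defn}
Let $a,b$ be words fixing a point $p$, with $\lambda=a'(p)<1$. By Sternberg's theorem there is a smooth coordinate $x$ centered at $p$ in which $a(x)=\lambda x$. We call $p$ \textit{rich} for $(a,b)$ if, in this coordinate, the second derivative and the Schwarzian derivative of $b$ at $0$ are both nonzero.

A \textit{linear neighborhood} of $p$ is a set $U=\{|x|<\epsilon\}\subset M$ whose closure lies in the coordinate domain. Its \textit{sides} are the components of $U\setminus\{p\}$. We let $E(U)$ be the set of edges on the paths of $a$ and of $b$ which start in $\overline U$.
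\end{defn}

Richness is an open condition on the $3$-jets of $a$ and $b$. The set $E(U)$ is compact and shrinks to a finite set as $\epsilon\to0$. In the next three lemmas $p$ is rich for $(a,b)$, $U$ is a linear neighborhood of $p$, and $J$ is a side of $U$. The lemmas are proved in Section \ref{sec:local}.

\begin{lem}\label{lem:orbits}
The closure of the $\Gamma$-orbit of any point of $J$ contains $J$.
\end{lem}

\begin{lem}\label{lem:closing}
Let $e\notin E(U)$ be an edge in the interior of $M$. Suppose that each end of $e$ is joined to $J$ by a path which does not use $e$. Then there are arbitrarily $C^\infty$-small perturbations of $f$, leaving $f$ unchanged near $E(U)$ and near $\partial M$, for which some word $W$ is the identity on an interval $[y,y']$ and moves points arbitrarily close to $y$ on its left.
\end{lem}

\begin{lem}\label{lem:dense}
Suppose that $\Gamma$ acts minimally on the interior of $M$, that $W\in\Gamma$ moves a point of $U$, and that one of the following holds:
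\begin{enumerate}
\item the support of $W$ is a compact subset of $U$;
\item $M=I$, $p=0$, $a'(1)<a'(0)$, and the support of $W$ is a compact subset of $U\cup U'$, where $U'$ is a linear neighborhood of $1$ for $a$ with $\overline U\cap\overline{U'}=\emptyset$.
\end{enumerate}
Then the $C^\infty$ closure of $\Gamma$ contains every element of $\Diff_+^\infty(M)$ with compact support in the interior of $M$.
\end{lem}

Now let $M=\T$. We quote two theorems.

\begin{thm}[{\cite[Main Theorem]{DKN2}}]\label{thm:DKN}
Let $\Gamma$ be a finitely generated nonabelian free group of orientation-preserving real-analytic diffeomorphisms of $\T$, with no finite orbit and with minimal set $\Lambda$. If $x\in\Lambda$ and $g'(x)\leq1$ for all $g\in\Gamma$, then a nontrivial element of $\Gamma$ fixes $x$.
\end{thm}

\begin{thm}[Antonov, Ghys, Margulis; see {\cite[Section 5.2]{G}}]\label{thm:prox}
Let $\Gamma\leq\Homeo_+(\T)$ act minimally and preserve no probability measure. Suppose that no nontrivial element of finite order in $\Homeo_+(\T)$ commutes with $\Gamma$. Then every proper closed arc can be mapped into every nonempty open set by an element of $\Gamma$.
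\end{thm}

We also need a general position lemma. Consider the separable Banach space of real $1$-periodic functions which extend continuously to the strip $|\mathrm{Im}\,z|\leq1$ and are holomorphic inside it. Let $\mathcal A$ be the Banach manifold of tuples of diffeomorphisms $f_i=\id+\varphi_i$ with all $\varphi_i$ in this space. It is dense in $(\Diff_+^\infty(\T))^n$. For a finite, possibly empty, subgraph $\Delta_0$ of the graph of some tuple in $\mathcal A$, let $\mathcal A(\Delta_0)$ be the submanifold of tuples whose graph contains $\Delta_0$.

\begin{lem}\label{lem:general}
The graph of a generic tuple in $\mathcal A(\Delta_0)$ has no finite subgraph $\Delta\supseteq\Delta_0$ with $\chi(\Delta)<\chi(\Delta_0)$. If $\Delta_0$ is empty, then moreover every cycle has multiplier different from $1$.
\end{lem}

{\bf Proof.} There are countably many combinatorial types for $\Delta$. Fix one, with $v$ vertices and $e>v$ edges outside $\Delta_0$. The placements of the new vertices at distinct points, away from the old ones, form a manifold of dimension $v$. Each new edge imposes an equation $f_i(x)=x'$, and the pairs $(x,i)$ are distinct for distinct edges of $\Delta$. Trigonometric polynomials interpolate arbitrary values at finitely many points. So these $e$ equations define a submersion in the variable $f\in\mathcal A(\Delta_0)$. By the parametric transversality theorem \cite[Theorem 19.1]{AR}, for generic $f$ they have no solution.

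For a cycle we have $e=v$. Multiplier $1$ is one more equation, which is independent of the others because derivatives can be interpolated as well. The same argument applies. $\square$

\bigskip

{\bf Proof of Theorem \ref{thm:smooth}.} Let $\mathcal U$ be the given open set. Morse--Smale diffeomorphisms of $\T$ are open and dense. So after shrinking $\mathcal U$ we may assume that every tuple in it satisfies:

\medskip

(a-i) $f_1$ has periodic points, and they are all hyperbolic;

\medskip

(a-ii) $f_2$ maps no periodic point of $f_1$ to a periodic point of $f_1$.

\medskip

An $f_1$-invariant probability measure is carried by the periodic points of $f_1$. Hence these tuples preserve no probability measure. In particular each has a unique minimal set, and this set is perfect.

\medskip

{\em Step 1: expanding words.} By Lemma \ref{lem:general}, choose $f\in\mathcal U\cap\mathcal A$ such that every component of its graph has at most one cycle, and no cycle has multiplier $1$. All stabilizers in $F$ are then cyclic. The kernel of $F\to\Gamma$ is a cyclic normal subgroup, so it is trivial. Let $\Lambda$ be the minimal set.

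If $x$ has nontrivial stabilizer, then a generator of the stabilizer has derivative greater than $1$ at $x$. With Theorem \ref{thm:DKN}, this shows that every $x\in\Lambda$ admits $g\in F$ with $g'(x)>1$. By compactness, and after composing such elements, there is $\ell$ such that every $x\in\Lambda$ admits $g$ of length at most $\ell$ with $g'(x)\geq2$.

For an infinite reduced word $\omega=(s_1,s_2,\dots)$ put $\omega_k=s_k\cdots s_1$. We say that $\omega$ \textit{expands} $x$ if, for some $N$,
\begin{equation}\label{eq:expand}
\omega_{k+N}'(x)\geq2\,\omega_k'(x)\quad\text{for all }k\geq0.
\end{equation}
This property survives deleting the first letter, or adding a first letter without cancellation, provided $x$ is moved accordingly.

We claim that every $x\in\Lambda$ is expanded by some word, with $N=N_0$ independent of $x$. Choose $g_1,g_2,\dots$ of length at most $\ell$ such that $G_j=g_j\cdots g_1$ satisfies $G_{j+1}'(x)\geq2G_j'(x)$. Join consecutive $G_j$ by geodesic segments in the Cayley tree of $F$, whose edges join $g$ to $sg$. Since $G_j'(x)\to\infty$, this path leaves every finite set, and so it converges to an end $\omega$. It visits the vertices $\omega_k$ for the first time in their natural order.

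Suppose that the first visit to $\omega_k$ occurs on the segment starting at $G_{j(k)}$. Then $j(k+N)-j(k)\geq N/\ell-2$. With $C=\max_{s\in S}\max s'$ we get
$$\omega_{k+N}'(x)/\omega_k'(x)\geq2^{N/\ell-2}C^{-2\ell},$$
and the claim follows.

\medskip

{\em Step 2: if every $x\in\Lambda$ is expanded by only one word $\omega(x)$, then $f$ is Schottky.} Condition \eqref{eq:expand} with $N=N_0$ is closed in $(x,\omega)$. By uniqueness, $\omega(x)$ is therefore continuous in $x$. Let $\Lambda_s$ be the set of $x\in\Lambda$ for which $\omega(x)$ begins with $s^{-1}$. These sets are compact and pairwise disjoint.

Let $x\in\Lambda_t$ and let $u$ be a nonempty word admissible for $t$, with last letter $s$. Then $u^{-1}$ followed by $\omega(x)$ is reduced and expands $u(x)$, so it equals $\omega(u(x))$. Thus $u(\Lambda_t)\subseteq\Lambda_s$. In particular all the $\Lambda_s$ are nonempty. If $u$ has length $L=2N_0$, we also get $u'(x)\leq1/4$.

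Write $B(A,\epsilon)$ for the closed $\epsilon$-neighborhood of $A$. Take $\epsilon$ so small that $u'\leq1/2$ on $B(\Lambda_t,2\epsilon)$ for all such $u$ of length $L$. Define
$$X_s=B(\Lambda_s,\epsilon)\ \cup\ \bigcup u\bigl(B(\Lambda_t,(1+k/L)\epsilon)\bigr).$$
The union is over all $t$ and all words $u$ admissible for $t$, of length $1\leq k<L$, with last letter $s$. For small $\epsilon$ the set $X_s$ lies in a small neighborhood of $\Lambda_s$. So the $X_s$ are disjoint finite unions of closed arcs, and they satisfy the contraction condition of Definition \ref{def:pp}.

Let $s'\neq s^{-1}$. The letter $s'$ maps a piece of $X_s$ of index $k<L-1$ into the interior of a piece of $X_{s'}$ of index $k+1$, where $B(\Lambda_s,\epsilon)$ has index $0$. It maps a piece of index $L-1$ into the interior of $B(\Lambda_{s'},\epsilon)$, because $s'u$ contracts by a factor $1/2$. So $f$ is Schottky.

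\medskip

{\em Step 3: otherwise, a perturbation creates a non-cyclic stabilizer.} From now on some $x\in\Lambda$ is expanded by two different words $\omega,\eta$. After moving $x$ along their common initial segment, we may assume that their first letters differ. Fix $N$ for which both satisfy \eqref{eq:expand}.

The set $\Lambda$ contains a periodic point $p$ of $f_1$, of minimal period $q$, say. Let $a=f_1^{\pm q}$, with the sign chosen so that $a'(p)<1$. Every orbit meets a small open arc about $p$ which $a$ strictly contracts into itself. By compactness, finitely many words suffice to bring all points of $\T$ into this arc. So we may shrink $\mathcal U$ around $f$ to ensure that, for every tuple in $\mathcal U$:

\medskip

(a-iii) the continuation of $p$ lies in the closure of every orbit.

\medskip

Consider a family $f^t=(f_i+t\varphi_i)_i$, where the $\varphi_i$ are trigonometric polynomials. Write $g^t$ for a word $g$ evaluated on $f^t$. Put $x_j=\omega_{jN}(x)$. There is a small $\rho>0$ such that, for all small $t$ and all $j$, the block of $N$ letters of $\omega$ which starts at $x_j$ has derivative at least $3/2$ on $B(x_j,\rho)$ and maps it over $B(x_{j+1},\rho)$. Hence there is a point $x_\omega(t)$, with $x_\omega(0)=x$, such that
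\begin{equation}\label{eq:shadow}
\bigl|(\omega_{jN}^t)^{-1}(y)-x_\omega(t)\bigr|\leq2\rho\,(2/3)^j\quad\text{for all }y\in B(x_j,\rho).
\end{equation}

The $t$-derivatives of $(\omega^t_{jN})^{-1}(x_j)$ are sums whose terms have a geometric majorant, and each term converges uniformly in $t$ as $j\to\infty$. So $x_\omega$ is $C^1$, and
$$\dot x_\omega(0)=-\sum_{k\geq1}\frac{v_k}{\omega_k'(x)},\qquad v_k=\frac{\partial s_k^t}{\partial t}\Big|_{t=0}(\omega_{k-1}(x)).$$
If the $k$-th step crosses the edge $(z,i)$ forwards, then $v_k=\varphi_i(z)$. If it crosses this edge backwards, then $v_k=-\varphi_i(z)/f_i'(z)$. The same discussion applies to $\eta$. Therefore
$$\dot x_\omega(0)-\dot x_\eta(0)=\sum_{(z,i)}\mu(z,i)\,\varphi_i(z),$$
where $\mu$ is an absolutely summable function on the edges which does not depend on the $\varphi_i$.

We show that $\mu\neq0$. The reverse of the path of $\eta$, followed by the path of $\omega$, is a bi-infinite path without backtracking. Each of its forward crossings contributes a negative amount to $\mu$, and each backward crossing a positive amount. So it is enough to find an edge which this path crosses in one direction only.

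The path lies in a component with at most one cycle. If it uses an edge of a cycle, let $e$ be such an edge; otherwise let $e$ be any edge of the path. In both cases the other edges of the path form a forest. Two consecutive crossings of $e$ in opposite directions would enclose a nonempty closed path without backtracking in this forest, which is impossible. Thus $\mu(e)\neq0$.

Trigonometric polynomials separate finite signed measures. So we can choose the $\varphi_i$ with $\dot x_\omega(0)\neq\dot x_\eta(0)$. Then $x_\omega(t)-x_\eta(t)$ has opposite signs at $t=\pm t_0$ for all small $t_0>0$.

Let $p(t)$ be the continuation of $p$. Choose a finite set of words $g$ such that the points $g(p)$ are $\rho/2$-dense in $\Lambda$. Take $t_0$ so small that $f^t\in\mathcal U$, and $g^t(p(t))$ is within $\rho/2$ of $g(p)$, for all these words and all $|t|\leq t_0$. For large $j$ choose $g,h$ in this set with $g(p)$ within $\rho/2$ of $\omega_{jN}(x)$ and $h(p)$ within $\rho/2$ of $\eta_{jN}(x)$. By \eqref{eq:shadow}, the continuous function
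$$(\omega_{jN}^{-1}g)^t(p(t))-(\eta_{jN}^{-1}h)^t(p(t))$$
has opposite signs at $\pm t_0$. It therefore vanishes at some $t_1$.

The word $h^{-1}\eta_{jN}\omega_{jN}^{-1}g$ then fixes $p(t_1)$. It is not a power of $f_1$, since otherwise it would fix $p(t)$ for all $t$. Hence the stabilizer of $p(t_1)$ for the tuple $f^{t_1}$ is not cyclic.

\medskip

{\em Step 4: a minimal tuple which contracts all arcs.} Write $p$ for $p(t_1)$. The graph of $f^{t_1}$ contains a finite connected subgraph $\Delta_0$ which contains the $f_1$-cycle through $p$, has no vertex of degree one, and has $\chi(\Delta_0)=-1$. Choose an edge $e_0$ of $\Delta_0$, off the $f_1$-cycle, whose removal does not disconnect $\Delta_0$. Let $b$ be the word of a loop in $\Delta_0$, based at $p$, which crosses $e_0$ exactly once.

Vary the second and third derivatives at $e_0$, keeping the $3$-jets at the other edges of $\Delta_0$ fixed. This varies $b''(p)$ and $b'''(p)$ freely and does not change the $3$-jet of $a$. So richness of $p$ is an open dense condition near $f^{t_1}$ in $\mathcal A(\Delta_0)$. By Lemma \ref{lem:general} there is $f^*\in\mathcal U\cap\mathcal A(\Delta_0)$ such that:

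\medskip

(b-i) $p$ is rich for $(a,b)$;

\medskip

(b-ii) the graph of $f^*$ has no finite subgraph $\Delta\supseteq\Delta_0$ with $\chi(\Delta)\leq-2$.

\medskip

Every tuple in $\mathcal U$ satisfying (b-i) acts minimally. Indeed, its minimal set is perfect and contains $p$ by (a-iii). So it meets a side of a linear neighborhood, and contains that side by Lemma \ref{lem:orbits}. A minimal set with nonempty interior is the whole circle.

Suppose that a nontrivial $\theta\in\Homeo_+(\T)$ of finite order commutes with $f^*$. Then $\langle\theta\rangle$ acts freely on the vertices and on the edges of the graph. If $\theta\Delta_0=\Delta_0$, the order of $\theta$ divides $\chi(\Delta_0)=-1$, which is absurd. So $\Delta_0\cap\theta\Delta_0$ is a proper subgraph of $\Delta_0$. Each of its components has at most one cycle, so its Euler characteristic is nonnegative. Then $\chi(\Delta_0\cup\theta\Delta_0)\leq-2$, contrary to (b-ii). Hence Theorem \ref{thm:prox} applies to $f^*$.

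Fix a linear neighborhood $U$ so small that $E(U)$ is not the set of all edges, and fix a side $J$. There is a word $g_0$ with
\begin{equation}\label{eq:contract}
g_0(\T\setminus U)\subset U.
\end{equation}
This inclusion persists under small perturbations.

\medskip

{\em Step 5: a relation.} The action of $F$ defined by $f^*$ is faithful. Otherwise every stabilizer would be non-cyclic, and a component disjoint from $\Delta_0$ would contradict (b-ii). Since $f^*$ is analytic, only countably many points have nontrivial stabilizer. So we can choose an edge $e\notin E(U)$ whose component is a tree.

By minimality and compactness, there is $m$ such that every point is joined to $J$ by a path of length at most $m$. From either end of $e$, walk $m+1$ steps away from $e$ in the tree, and then follow such a path. This joins that end to $J$ without using $e$.

Lemma \ref{lem:closing} now gives a tuple $\tilde f\in\mathcal U$, satisfying (b-i) and \eqref{eq:contract} with the same $U$, for which some word $W\neq\id$ is the identity on an interval. By Step 4 the tuple $\tilde f$ acts minimally. So a conjugate of $W$ is the identity near $p$. A further conjugate, by a power of $a$, is the identity on $U$. Conjugating by $g_0$, we obtain a nontrivial element with compact support in $U$. By Lemma \ref{lem:dense}, $\tilde f$ generates a dense subgroup.

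By density, this last element has a conjugate whose support is disjoint from its own. The two generate a copy of $\mathbb{Z}^2$. $\square$

\bigskip

In short, two expanding words at one point are two recipes for locating that point, and they respond differently to a perturbation. Each recipe is approximated by points in the orbit of $p$, so two such points are forced to cross. If no point has two expanding words, the first letter of the expanding word is the ping-pong partition.

\bigskip

{\bf Proof of Theorem \ref{thm:circle}.} The set $\Omega_n$ is a $G_\delta$: for each member of a countable base, the condition that some word in $f$ belongs to it is open. The ping-pong tuples form an open set, and so do the Schottky tuples when $r\geq1$. The union of $\Omega_n$ with either open set is thus a $G_\delta$. It is dense by Theorem \ref{thm:smooth}, because $\Diff_+^\infty(\T)$ is dense in $\Diff_+^r(\T)$. $\square$

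\section{Relations near a Rich Point}\label{sec:local}

In this section we prove Lemmas \ref{lem:orbits}, \ref{lem:closing} and \ref{lem:dense}. We work in the coordinate in which $a(x)=\lambda x$, and we put $e_k=x^{k+1}\partial_x$. A germ has \textit{order $k$} if it equals $x+\kappa x^{k+1}+\cdots$ with $\kappa\neq0$. Since $[e_k,e_l]=(l-k)e_{k+l}$, the commutator of two germs of different orders $k,l$ has order $k+l$.

Modulo $x^4$ we can write $b=b'(0)\exp(\beta_1e_1+\beta_2e_2)$. Richness means that $\beta_1\beta_2\neq0$. The word $c_1=b^{-1}a^{-1}ba$ satisfies
\begin{equation}\label{eq:c1}
c_1\equiv\exp(\alpha_1e_1+\alpha_2e_2)\pmod{x^4},\qquad\alpha_k=(\lambda^k-1)\beta_k\neq0.
\end{equation}
Put $c_3=[c_1,a^{-1}c_1a]$. Its leading term is, up to sign, $\alpha_1\alpha_2(\lambda^2-\lambda)e_3$, so it has order $3$. Put $c_{k+1}=[c_1,c_k]$ for $k\geq3$. Then $c_k$ has order $k$ for $k=1$ and for all $k\geq3$. At any other common fixed point of $a$ and $b$, the word $c_k$ has order at least $k$. Rescaling gives
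\begin{equation}\label{eq:rescale}
\phi_{k,m}:=a^{-m}c_ka^m=\id+\kappa_k\lambda^{km}\bigl(x^{k+1}+o(1)\bigr),\qquad\kappa_k\neq0,
\end{equation}
as $m\to\infty$, in the $C^\infty$ topology on compact subsets of $U$.

We will use the convergence of Euler's method in the following form. If $(h_m-\id)/\epsilon_m\to X$ in the $C^\infty$ topology, where $\epsilon_m\to0$, then
\begin{equation}\label{eq:euler}
h_m^{\lfloor t/\epsilon_m\rfloor}\longrightarrow\exp(tX)
\end{equation}
in the $C^\infty$ topology, on any compact set whose flow up to time $t$ stays in the region of convergence.

Call a word in $a^{\pm1},b^{\pm1}$ \textit{local at $y\in U$} if the successive images of $y$ under these letters all lie in $U$. Its path from $y$, and from all points near $y$, then uses only edges of $E(U)$.

\begin{lem}\label{lem:jets}
Let $y\in J$ and $0\leq r<\infty$. The $r$-jets at $y$ of words local at $y$ are dense in the manifold $\mathcal J$ of $r$-jets at $y$ of orientation-preserving local diffeomorphisms with value in $J$.
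\end{lem}

{\bf Proof.} Let $Z\subseteq\mathcal J$ be the closure of this set of jets. It contains the jet of the identity. For large $m$, the words $\phi_{k,m}^{\pm1}$ are local at all points of a given compact subset of $J$. By \eqref{eq:rescale} and \eqref{eq:euler}, $Z$ is invariant under the local flows of the fields $e_k$, $k\geq3$, acting on $\mathcal J$ by composition.

The fields $x^4P(x)\partial_x$, with $P$ a polynomial, realize every $r$-jet of a vector field at every point $x\neq0$. So the prolongations of the $e_k$ span every tangent space of $\mathcal J$. Hence $Z$ is open. Since $\mathcal J$ is connected, $Z=\mathcal J$. $\square$

\medskip

Lemma \ref{lem:orbits} is the case $r=0$.

\bigskip

{\bf Proof of Lemma \ref{lem:closing}.} It suffices to find arbitrarily $C^r$-small perturbations for each finite $r\geq1$. Write $e=(z,i)$. Let $g_1$ and $g_2$ be the words of the given paths, from $z$ and from $f_i(z)$ respectively.

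Choose a closed interval $V$ about $z$, in the interior of $M$, such that $V\times\{i\}$ misses $E(U)$ and the edges of these two paths. A modification of $f_i$ supported inside $V$ does not affect local words. It also does not affect $g_1$ on a fixed neighborhood of $z$, or $g_2$ on a fixed neighborhood of $f_i(z)$.

Put $y=g_1(z)$. By Lemma \ref{lem:jets}, there is a word $u$, local at $y$, whose $r$-jet at $y$ is as close as we wish to that of $g_2f_ig_1^{-1}$. Then the germ $h=g_2^{-1}ug_1$ at $z$ has $r$-jet as close as we wish to that of $f_i$.

We change $f_i$ in three stages.
\begin{enumerate}
\item Add a small polynomial, multiplied by a fixed cutoff function supported in $V$, so that the $r$-jets of $f_i$ and $h$ at $z$ agree.
\item Use a cutoff function at a very small scale to make $f_i$ equal to $h$ near $z$. Since the $r$-jets agree, this change tends to $0$ in the $C^r$ norm with the scale.
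\item Add a small smooth function, supported in $V$, which vanishes on the right of $z$ and is positive immediately to its left.
\end{enumerate}
For the new tuple, the word $W=u^{-1}g_2f_ig_1^{-1}$ is the identity immediately to the right of $y$, and moves the points immediately to its left. $\square$

\bigskip

{\bf Proof of Lemma \ref{lem:dense}.} Let $H$ be the closure of $\Gamma$. Let $\mathfrak h$ be the set of smooth vector fields on $M$, vanishing on $\partial M$, whose flows lie in $H$. It is closed and $\Gamma$-invariant. By \eqref{eq:euler}, it contains every limit of $(h_m-\id)/\epsilon_m$ with $h_m\in H$. Applying this to products and commutators of flows shows that $\mathfrak h$ is a Lie algebra.

Fix $k\geq3$ and consider
$$h_m=\phi_{k,m}W\phi_{k,m}^{-1}W^{-1}.$$
This diffeomorphism depends only on the restriction of $\phi_{k,m}$ to the support of $W$. In case (2), on compact subsets of $U'$ we have $\phi_{k,m}=\id+O(a'(1)^{km})=\id+o(\lambda^{km})$. So in both cases \eqref{eq:rescale} gives
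$$h_m=\id+\kappa_k\lambda^{km}\bigl(e_k-W_*e_k+o(1)\bigr)$$
in the $C^\infty$ topology on \emph{all} of $M$. Here $e_k-W_*e_k$ has compact support in $U$ and is extended by zero. Thus $e_k-W_*e_k\in\mathfrak h$.

Every field $X$ with compact support in $U\setminus\{p\}$ is a $C^\infty$ limit on $\overline U$ of fields $x^4P(x)\partial_x$. Hence $X-W_*X\in\mathfrak h$ for all such $X$.

Choose an open interval $K$ such that $W^{-1}K$, $K$ and $WK$ are disjoint subsets of $U\setminus\{p\}$. For fields $X,Y$ with compact support in $K$ we obtain
$$[X,Y]=[X-W_*X,\;Y-W_*^{-1}Y]\in\mathfrak h.$$
These brackets span all fields with compact support in $K$. Indeed,
$$2\zeta\partial_x=[\partial_x,x\zeta\partial_x]-[x\partial_x,\zeta\partial_x],$$
and $\partial_x$ and $x\partial_x$ may be cut off away from the support of $\zeta$.

By minimality, the images of $K$ cover the interior of $M$. Using a partition of unity, we see that $\mathfrak h$ contains every field with compact support in the interior. Each diffeomorphism in the statement is the time-one map of a time-dependent field of this kind. It is therefore a limit of products of flows in $H$. $\square$

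\section{Generic Subgroups of $\Diff_+(I)$}

{\bf Proof of Theorem \ref{thm:interval}.} The condition that the closure of $\Gamma$ contains $\ker\pi$ is a $G_\delta$ condition. The smooth elements of $\ker\pi$ are $C^r$-dense in $\ker\pi$. So it is enough to show that the condition holds for a dense set of tuples when $r=\infty$.

Let an open set of tuples be given. We may assume that it contains a tuple for which $\pi(f_1)$ and $\pi(f_2)$ are linearly independent. Primitive integer vectors have dense directions. So some primitive integer combination of these two vectors lies in the cone $\{(v_0,v_1):v_1<2v_0<0\}$.

Every primitive vector is the abelianization of a member of a basis of the free group of rank two. A change of basis induces a homeomorphism of the space of tuples which preserves the generated group. After such a change and a small perturbation we may therefore assume the following, with $a=f_1$ and $b=f_2$:

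\medskip

(c-i) $\lambda_0=a'(0)$ and $\lambda_1=a'(1)$ satisfy $\lambda_1<\lambda_0^2<1$;

\medskip

(c-ii) both endpoints are rich for $(a,b)$;

\medskip

(c-iii) $a$ and $b$ have no common fixed point in $(0,1)$.

\medskip

These conditions are open. By (c-iii), from each point of $(0,1)$ there is a strictly decreasing path converging to $0$: at each step apply the letter which moves the point furthest to the left. With Lemma \ref{lem:orbits}, it follows that every tuple satisfying these conditions acts minimally on $(0,1)$.

By (c-ii), there is a point $z\in(0,1)$ moved by both $a$ and $b$. Two different edges $e,e'$ then join $z$ to points on its left. Take linear neighborhoods $U$ of $0$ and $U'$ of $1$, with disjoint closures and with $e\notin E(U)$. Put $J=U\setminus\{0\}$. A decreasing path joins the left end of $e$ to $J$. The edge $e'$, followed by a decreasing path, joins $z$ to $J$. Neither path uses $e$.

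Apply Lemma \ref{lem:closing}, and let $\Gamma$ be the group generated by the perturbed tuple. It contains an element $W$ which is the identity on some $[y,y']$ and moves points to the left of $y$.

We claim that the interval $K=I\setminus(U\cup U')$ can be mapped into $(y,y')$. First move $K$ very close to $0$, and then iterate whichever of $c_1^{\pm1}$ attracts to $0$. Since $c_1$ has order $1$, the $N$-th iterate of each point is asymptotic to $\mathrm{const}/N$, with a constant independent of the point. So the ratio of the endpoints of the images of $K$ tends to $1$. Applying negative powers of $a$, we obtain images of $K$ which shrink to a point of $J$. By minimality, this point can be moved into $(y,y')$, which proves the claim.

Thus a conjugate of $W$ satisfies case (2) of Lemma \ref{lem:dense}. So the closure of $\Gamma$ contains all diffeomorphisms with compact support in $(0,1)$.

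\medskip

It remains to treat the jets at the endpoints. Fix a finite $r\geq3$. Let $H_r$ be the closure of the set of pairs of $r$-jets, at $0$ and at $1$, of elements of $\Gamma$. Let $N_r$ be the group of $r$-jets tangent to the identity. We show that $H_r\supseteq N_r\times N_r$.

Suppose that $g=(g_0,g_1)\in H_r$, where $g_0$ has order $k<r$, the jet $g_1$ has order at least $l$, and $\lambda_1^l<\lambda_0^k$. Then suitable powers of $a^{-m}ga^m$ converge to $(\exp(te_k),\id)$, for any given $t\in\R$. Apply this to $c_k$ with $l=k$, for $k=1$ and $3\leq k<r$. Next apply it to the product of the jets of $c_1$ with $(\exp(-\alpha_1e_1),\id)$. By \eqref{eq:c1} and (c-i), we may here take $k=2$ and $l=1$. The resulting one-parameter groups generate $N_r\times\{\id\}$, so this group lies in $H_r$.

It follows that $(\id,g_1)\in H_r$ whenever $g_1$ is the jet at $1$ of an element of $[\Gamma,\Gamma]$. The same rescaling, carried out at the rich point $1$ alone, shows that these jets are dense in $N_r$. Hence $H_r\supseteq N_r\times N_r$.

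Now let $h\in\ker\pi$. Choose $g\in\Gamma$ whose $r$-jets at both endpoints are close to those of $h$. Write $h^{-1}g=\sigma\psi$, where $\sigma$ is $C^r$-close to the identity and $\psi$ has the $r$-jet of the identity at both endpoints. Then $\psi$ is a $C^r$ limit of smooth diffeomorphisms $\psi_j$ with compact support in $(0,1)$. The maps $g\psi_j^{-1}$ lie in the closure of $\Gamma$ and converge to $h\sigma$ in the $C^r$ topology. Since $r$ is arbitrary, $h$ lies in the $C^\infty$ closure of $\Gamma$. This proves the first assertion.

Finally, in every regularity the homomorphism $\pi$ is continuous and open. A closed subgroup containing $\ker\pi$ is therefore the preimage of a closed subgroup of $\R^2$. A generic pair of vectors generates a lattice, and by Kronecker's theorem a generic triple generates a dense subgroup. The remaining assertions follow. $\square$

\section{Stable Subgroups}\label{sec:stable}

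We first recall why ping-pong excludes density. Let $u$ be a nontrivial reduced word, with first letter $s_1$ and last letter $s$. Choose $t\notin\{s_1^{-1},s\}$. Then $u(X_t)\subseteq X_s$. So $u$ moves some point by at least the least distance between two of the sets $X_s$. Hence the group is freely generated and $C^0$-discrete.

For each $k$, consider the union of the sets $u(X_t)$ over all $t$ and all words $u$ of length $k$ admissible for $t$. These unions decrease with $k$. Their intersection is a nonempty closed invariant set, and it is not the whole circle. So the action is not minimal.

\bigskip

{\bf Proof of Corollary \ref{cor:sharp}.} Suppose that a $C^1$ tuple plays ping-pong, and let $\kappa=\min_{s\in S}\min s'$. For each $s$, the $2n-1$ sets $s(X_t)$ are disjoint compact subsets of the interior of $X_s$. Comparing lengths, we get
$$\sum_s|X_s|>\sum_s\sum_{t\neq s^{-1}}|s(X_t)|\geq(2n-1)\,\kappa\sum_t|X_t|.$$
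Thus $\kappa<1/(2n-1)$. So the open set in the statement contains no ping-pong tuple, and Theorem \ref{thm:circle} applies.

For sharpness, take disjoint closed arcs $X_s$ of equal length, slightly less than $1/(2n)$. Let $f_i$ map the complement of $X_{f_i^{-1}}$ affinely onto a slightly shorter concentric subarc of $X_{f_i}$. Let it map $X_{f_i^{-1}}$ affinely onto the rest of the circle. This tuple plays ping-pong, and its slopes are arbitrarily close to $(2n-1)^{\pm1}$. Smoothing by convolution preserves both properties. A neighborhood of the smoothed tuple misses $\Omega_n$. $\square$

\bigskip

{\bf Proof of Corollary \ref{cor:stable}.} A tuple of the second kind in Theorem \ref{thm:smooth} generates a group which is not free, is not discrete, and acts minimally. This proves the first assertion.

By the same theorem, a structurally stable tuple is conjugate either to a Schottky tuple or to a tuple satisfying a nontrivial relation. In the latter case all nearby tuples would satisfy that relation. This is impossible, since freely generating tuples are dense by Lemma \ref{lem:general}, as in Step 1. So the former case holds, and playing ping-pong is invariant under conjugacy. $\square$

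\bigskip

{\bf Proof of Corollary \ref{cor:ergodic}.} In a chart, let $K=(-1,1)$ and $K'=(-2,2)$. Consider the following conditions on finitely many diffeomorphisms $g_+,g_-,h_1,\dots,h_m$ of the circle:
\begin{enumerate}
\item $g_\pm$ map $\overline{K'}$ into $K'$ with derivative less than $1$, and $\overline K\subset g_+(K)\cup g_-(K)$;
\item the arcs $h_j(K)$ cover $\T$, and so do the sets $\{h_j'>1\}$.
\end{enumerate}
These conditions are $C^1$-open. They can be satisfied; for instance, take $g_\pm(x)=\frac23x\pm\frac12$ on $\overline{K'}$. So every tuple in $\Omega_n$ has a neighborhood on which a fixed finite set of words satisfies them.

By (1), every point of $K$ lies in arbitrarily short images of $K$ under compositions of $g_\pm$. Hence every orbit meeting $K$ is dense in $K$. By (2), the action is then minimal, and every point is expanded by some element. A minimal action of a finitely generated group of $C^2$ diffeomorphisms with the latter property is ergodic for Lebesgue measure \cite[Theorem A]{DKN1}.

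The union of these neighborhoods with the set of Schottky tuples is open. It is dense by Theorem \ref{thm:circle}. $\square$

\end{document}
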